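# Serrin's theorem for the fractional p-Laplacian, in smooth and rough domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s<1$ and $1<p<\infty$. Let $u$ solve $(-\Delta_p)^su=1$ in a bounded open set $\Omega$, with $u=0$ outside $\Omega$. We prove that if $u/\operatorname{dist}(\cdot,\Omega^c)^s$ is bounded and is constant on $\partial\Omega$, then $\Omega$ is a ball. This holds for Lipschitz sets and for a larger class of sets of finite perimeter, with the boundary condition imposed only almost everywhere. It extends to semilinear equations. For $p=2$ it removes the smoothness and convexity assumptions of earlier work.

## 1. Introduction

Throughout, $n\ge2$, $0<s<1$, $1<p<\infty$, and $\Omega\subset\mathbb R^n$ is a nonempty bounded open set, not necessarily connected. Put $\delta(x)=\operatorname{dist}(x,\Omega^c)$. We study the overdetermined problem

$$(-\Delta_p)^su=f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\Omega^c,\qquad u/\delta^s=c\ \text{ on }\partial\Omega. \tag{1.1}$$

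### 1.1 Known results

For the Laplacian, Serrin [Se] proved that the corresponding problem is solvable only in balls. For the torsion problem $f=1$, Garofalo and Lewis [GL] extended this to the $p$-Laplacian. Figalli and Zhang [FZ] treated the Laplacian in Lipschitz and rougher domains.

The results on (1.1) known to me all concern the linear case $p=2$.

* Dalibard and Gérard-Varet [DG] treated $n=2$, $s=1/2$, $f=1$.
* Fall and Jarohs [FJ] treated $C^2$ sets and locally Lipschitz $f$. As recorded in [DM], their proof also needs $u/\delta^s\in C^1(\overline\Omega)$.
* Biswas and Jarohs [BJ] extended that method to generators of subordinate Brownian motions, assuming that the boundary quotient is $C^2$.
* Djitte and Minlend [DM] treated convex $C^{1,1}$ sets and $f(u)=\lambda u^q$ with $0\le q\le1$.
* Deng [De] treated $C^3$ domains and $f(u)=\lambda u^q$ with $0<q<1$.

For $p\ge2$, Ochoa and Salort [OS] studied a variant with a radial boundary datum $q(|x|)$, by comparison with concentric balls. Such a comparison does not decide the case of a constant datum.

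To my knowledge, (1.1) has been open for every $p\ne2$, even for $f=1$ and smooth $\Omega$. It has also been open for $p=2$ in Lipschitz sets.

### 1.2 New results

Write

$$\varphi(\xi)=|\xi|^{p-2}\xi,\qquad Dv(x,y)=v(x)-v(y),\qquad d\mu=|x-y|^{-n-sp}\,dx\,dy,$$

$$E(v)=\frac1p\int|Dv|^p\,d\mu,\qquad \langle Lu,w\rangle=\int\varphi(Du)\,Dw\,d\mu .$$

This fixes the normalization of $L=(-\Delta_p)^s$. Let $X(\Omega)$ be the space of functions in $W^{s,p}(\mathbb R^n)$ that vanish a.e. outside $\Omega$. Let $f$ be a locally bounded Borel function and put $F(\tau)=\int_0^\tau f$.

A *solution* is a function $u\in X(\Omega)\cap C(\mathbb R^n)$ such that $\langle Lu,w\rangle=\int_\Omega f(u)w$ for all $w\in X(\Omega)$.

**Theorem 1.** *Let $\Omega$ be Lipschitz, and let $u\in X(\Omega)$ be the weak solution of $(-\Delta_p)^su=1$ in $\Omega$. Suppose that $u/\delta^s$ is bounded and has the same nontangential limit at $\mathcal H^{n-1}$-almost every point of $\partial\Omega$. Then $\Omega$ is a ball.*

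If $\Omega$ is $C^{1,1}$ and $Lu$ is bounded in $\Omega$, then $u/\delta^s$ extends continuously to $\overline\Omega$ [IMS2, IM]. In a ball the torsion function is radial, by uniqueness. So among $C^{1,1}$ sets, the quotient in Theorem 1 is constant on the boundary if and only if the set is a ball.

For the general statement, call $\Omega$ *admissible* if

$$\mathcal H^{n-1}(\partial\Omega)<\infty\qquad\text{and}\qquad\mathcal H^{n-1}(\partial\Omega\setminus\partial^*\Omega)=0,$$

where $\partial^*\Omega$ is the reduced boundary. Lipschitz sets are admissible, and cusps are allowed. Let $\nu$ denote the measure-theoretic **inner** unit normal.

We say that $u$ has *boundary slope* $\psi$ if $|u|\le C\delta^s$ and, for $\mathcal H^{n-1}$-a.e. $x\in\partial\Omega$,

$$\lim_{a\downarrow0}\frac{u(x+a\theta)}{a^s}=\psi(x)\,(\theta\cdot\nu(x))^s\qquad\text{for all unit vectors $\theta$ with }\theta\cdot\nu(x)>0. \tag{1.2}$$

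We use the following alternative hypotheses. The conditions on $f$ are needed only on the range of $u$.

* **(F1)** $f$ is nonincreasing.
* **(F2)** $s>\frac12-\frac1p$, and $f(\tau)-K\tau$ is nonincreasing for some $K\ge0$.
* **(F3)** $s>\frac12-\frac1p$, $\Omega$ is Lipschitz, $u\ge c_0\delta^s$ for some $c_0>0$, and $f(\tau)-K\log\tau$ is nonincreasing on $(0,\max u]$ for some $K\ge0$.
* **(F4)** $f$ is continuous and $u\in BV(\mathbb R^n)$.

The inequality $s>\frac12-\frac1p$ is automatic if $p\le2$ or $s\ge\frac12$. Hypothesis (F2) allows every locally Lipschitz $f$, and (F3) allows every power $\lambda\tau^q$ with $q\ge0$.

**Theorem 2.** *Let $\Omega$ be admissible. Let $u\ge0$, $u\not\equiv0$, be a solution with constant boundary slope $c\ge0$, and assume one of (F1)–(F4). Then $\Omega$ is a ball, and in $\Omega$ the function $u$ is positive, radial and strictly decreasing.*

Theorem 1 is a special case. The torsion function is nonnegative, as one sees by testing with its negative part. It is continuous in $\Omega$ [IMS1], hence on $\mathbb R^n$ when $u\le C\delta^s$. In a Lipschitz set, $\delta(x+a\theta)/a\to\theta\cdot\nu(x)$ at almost every boundary point whenever $\theta\cdot\nu(x)>0$, which gives (1.2).

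The proof also yields a Pohozaev identity.

**Theorem 3.** *Let $\Omega$ be admissible. Let $u$ be a solution, possibly sign-changing, with boundary slope $\psi$, and assume one of (F1)–(F4). Then*

$$n\int_\Omega F(u)-\frac{n-sp}{p}\int_\Omega uf(u)=-\Lambda_n\int_{\partial\Omega}|\psi|^p\,x\cdot\nu\,d\mathcal H^{n-1},$$

*where $\Lambda_n>0$ is the constant (4.1), which depends only on $n,s,p$.*

For $p=2$ and $C^{1,1}$ domains this identity is due to Ros-Oton and Serra [RS]. For general $p$ it was recently proved in [P], for $C^2$ domains, locally Lipschitz $f$ and the same range $s>\frac12-\frac1p$. Theorem 3 adds rougher domains and the other classes of $f$.

Two limits of these results should be noted. In sets rougher than $C^{1,1}$, the bound $|u|\le C\delta^s$ is a hypothesis. When $s\le\frac12-\frac1p$, a general Lipschitz $f$ is covered only if $u\in BV$. Theorem 1 has no restriction on $s$ or $p$.

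### 1.3 Method

The moving plane proof of Biswas and Jarohs [BJ] rests on two facts. A radially decreasing kernel gives a sign when it is paired with an antisymmetric function. The boundary behaviour of solutions is governed by a one-dimensional half-line profile. In [BJ] these facts yield Hopf and corner lemmas for the difference between $u$ and its reflection. For $p\ne2$ that difference solves a degenerate equation, and the corner argument needs regularity that is not available.

Analogues of both facts appear in our proof, applied to different objects.

1. We apply the reflection inequality to the intervals that make up the level sets of $u$. Their interaction is bilinear for every $p$. If $u$ is not symmetric, sliding these intervals towards a plane for time $t$ lowers the energy by at least $\gamma t$, with $\gamma>0$.
2. We prove a sharp minimality property of the half-line profile and apply it on almost every line in $\mathbb R^n$. It shows that the sliding lowers the energy of a solution of (1.1) by at most $o(t)$.

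The sliding is continuous Steiner symmetrization [Br1], in the constant-speed form of [CHVY]. Continuous symmetrization was applied to overdetermined problems in [BH, Br2, DM]. The strict decrease of fractional energies under it is due to Delgadino and Vaughan [DV]; we prove the version we need.

The main new step is the second one, Proposition 6. It is a one-sided Hadamard formula for deformations whose normal velocity is merely bounded and measurable.

## 2. Preliminaries

Constants $C$ may depend on $n,s,p,\Omega,u,f$. Integrals over $\partial\Omega$ are taken with respect to $\mathcal H^{n-1}$.

### 2.1 The convexity remainder

Put

$$\beta(\xi,\eta)=\frac{|\eta|^p}p-\frac{|\xi|^p}p-\varphi(\xi)(\eta-\xi)\ge0,\qquad \Phi_\xi(h)=(|\xi|+|h|)^{p-2}h^2,$$

with $\Phi_0(0)=0$. Both are $p$-homogeneous. Comparing them at $\xi=1$, as $h\to0$ and as $|h|\to\infty$, gives

$$C^{-1}\Phi_\xi(h)\le\beta(\xi,\xi+h)\le C\Phi_\xi(h).$$

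The function $\Phi_\xi(h)$ increases with $|h|$, and $\Phi_\xi(2h)\le C\Phi_\xi(h)$. We also have

$$\Phi_\xi(h+h')\le C\big(\Phi_\xi(h)+\Phi_\xi(h')\big),\qquad |h|^p\le C\big(\Phi_\xi(h)+|\xi|^p\big). \tag{2.1}$$

With $\bar p=\max(p,2)$,

$$|\xi-\eta|^{\bar p}\le C_R\,\beta(\xi,\eta)\qquad\text{if }|\xi|,|\eta|\le R. \tag{2.2}$$

### 2.2 Lines

On the set of lines we use the measure

$$\int g(\ell)\,d\ell=\frac12\int_{S^{n-1}}\int_{\theta^\perp}g(z+\mathbb R\theta)\,dz\,d\theta.$$

On a line, let $d\mu_1=|a-b|^{-1-sp}\,da\,db$. Polar coordinates give

$$\int g\,d\mu=\int\Big(\int_{\ell\times\ell}g\,d\mu_1\Big)d\ell. \tag{2.3}$$

From now on $\Omega$ is admissible. We use four standard facts from [AFP, Chapters 2 and 3]: the area formula, the slicing theorem for sets of finite perimeter, De Giorgi's blow-up theorem, and the density theorem for Hausdorff measure.

* **(G1)** For each unit vector $\theta$ and each Borel $g\ge0$,
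$$\int_{\theta^\perp}\sum_{x\in\partial\Omega\cap(z+\mathbb R\theta)}g(x)\,dz=\int_{\partial\Omega}g\,|\theta\cdot\nu|.$$
* **(G2)** For each $\theta$, almost every line parallel to $\theta$ is *regular*. This means that it meets $\partial\Omega$ in finitely many points $x$, that $\theta\cdot\nu(x)\ne0$ at each of them, and that for small $|a|$ we have $x+a\theta\in\Omega$ exactly when $a\,\theta\cdot\nu(x)>0$.
* **(G3)** For a.e. $x\in\partial\Omega$, the sets $(\Omega-x)/t$ converge in $L^1_{\rm loc}$ to $\{z:z\cdot\nu(x)>0\}$ as $t\downarrow0$.
* **(G4)** If $P\subset\partial\Omega$ is Borel, then $\mathcal H^{n-1}(P\cap B_r(x))=o(r^{n-1})$ for a.e. $x\in\partial\Omega\setminus P$.

By (G1), the function $\ell\mapsto\#(\ell\cap\partial\Omega)$ is integrable.

### 2.3 Test functions that do not vanish outside $\Omega$

Let $u$ be a solution with $|u|\le C\delta^s$. For $x\notin\overline\Omega$ and a line $\ell$ through $x$, put

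$$N(x)=2\int_{\mathbb R^n}\frac{\varphi(u(y))}{|x-y|^{n+sp}}\,dy,\qquad N_\ell(x)=2\int_\ell\frac{\varphi(u(y))}{|x-y|^{1+sp}}\,dy.$$

Let $d_\ell(x)=\operatorname{dist}(x,\ell\cap\partial\Omega)$. Since $|u(y)|\le C|x-y|^s$, we have

$$|N_\ell(x)|\le C\,d_\ell(x)^{-s}. \tag{2.4}$$

The same bound holds with $|u|$ in place of $u$.

Let $v$ be bounded with compact support. By (2.3),

$$\int_{\Omega^c}Nv=\int\Big(\int_{\ell\setminus\Omega}N_\ell\,v\Big)d\ell.$$

These integrals converge absolutely. Indeed, splitting into $d_\ell<r$ and $d_\ell\ge r$ gives, for every $r>0$,

$$\int_{\Omega^c}|Nv|\le C\sup_{\Omega^c}|v|\,\Big(r^{1-s}+r^{-s}\,\big|\{v\ne0\}\setminus\Omega\big|\Big). \tag{2.5}$$

**Lemma 4.** *For every bounded, compactly supported $w\in W^{s,p}(\mathbb R^n)$,*

$$\langle Lu,w\rangle=\int_\Omega f(u)w-\int_{\Omega^c}Nw.$$

*Proof.* Suppose first that $w$ vanishes near $\partial\Omega$. Then $w$ is the sum of an element of $X(\Omega)$ and a $W^{s,p}$ function supported away from $\overline\Omega$. The formula holds for the first by the equation, and for the second by the definition of $N$.

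For the general case, fix $x_0\in\partial\Omega$ and $r<1/4$. Choose $1/r$-Lipschitz functions with

$$1_{B_r(x_0)}\le\zeta\le1_{B_{2r}(x_0)}\le\eta\le1_{B_{3r}(x_0)}.$$

If $\eta(x)\ge\eta(y)$, write $D(\eta^pu)=\eta(x)^pDu+u(y)D(\eta^p)$. Young's inequality gives

$$\varphi(Du)\,D(\eta^pu)\ge\tfrac12\eta(x)^p|Du|^p-C|u(y)|^p|D\eta|^p.$$

Test the equation with $\eta^pu$ and use $|u(y)|\le C\min(|y-x_0|^s,1)$. This yields

$$\int\max(\eta(x),\eta(y))^p|Du|^p\,d\mu\le Cr^n+C\int|u(y)|^p|D\eta|^p\,d\mu\le Cr^n\log\tfrac1r.$$

The maximum equals $1$ wherever $D\zeta\neq0$, and $\int|D\zeta|^pd\mu\le Cr^{n-sp}$. By Hölder's inequality,

$$\int|Du|^{p-1}|D\zeta|\,d\mu\le Cr^{n-s}\log\tfrac1r.$$

Since $\mathcal H^{n-1}(\partial\Omega)<\infty$ and $s<1$, we can cover $\partial\Omega$ by finitely many such balls $B_{r_i}(x_i)$ with $\sum r_i^{n-s}\log(1/r_i)<1/j$. Let $Z_j$ be the maximum of the corresponding functions $\zeta_i$. Then $|DZ_j|\le\sum_i|D\zeta_i|$ and $|\operatorname{supp}Z_j|\to0$. Hence

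$$|\langle Lu,Z_jw\rangle|\le\int Z_j(x)|Du|^{p-1}|Dw|\,d\mu+\frac{C\|w\|_\infty}{j}\longrightarrow0.$$

Apply the first case to $(1-Z_j)w$ and let $j\to\infty$. ∎

For bounded, compactly supported $v\in W^{s,p}(\mathbb R^n)$, define

$$J(v)=E(v)-\int F(v),\qquad Q(v)=\int\beta(Du,Dv)\,d\mu-\int_{\Omega^c}Nv,$$

$$\mathcal R(v)=\int_{\mathbb R^n}\big[F(v)-F(u)-f(u)(v-u)\big].$$

Lemma 4 with $w=v-u$ gives the identity

$$J(v)-J(u)=Q(v)-\mathcal R(v)-f(0)\int_{\Omega^c}v. \tag{2.6}$$

## 3. A sharp inequality for the half-line profile

In this section all functions are defined on $\mathbb R$. Let $U(a)=a_+^s$ and $U_\lambda=U(\cdot-\lambda)$. For $a<\lambda$ put

$$n_\lambda(a)=2\int_{\mathbb R}\frac{\varphi(U_\lambda(b))}{|a-b|^{1+sp}}\,db=\text{const}\cdot(\lambda-a)^{-s},$$

and put $n_\lambda(a)=0$ for $a\ge\lambda$. Define

$$\mathcal B(V,v)=\int\beta(DV,Dv)\,d\mu_1,\qquad G(v)=\mathcal B(U,v)-\int n_0v,\qquad\Lambda=\mathcal B(U,U_1).$$

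**Lemma 5.** *We have $0<\Lambda<\infty$. If $\lambda\in\mathbb R$, and $v$ is measurable, locally bounded and zero a.e. on $(-\infty,\lambda)$, then*

$$G(v)\ge\Lambda\lambda.$$

It is essential that the same constant works for both signs of $\lambda$.

*Proof.* By scaling, there is a finite constant $C_*$ with

$$\int_{-\infty}^a\frac{(U(a)-U(b))^p}{(a-b)^{1+sp}}\,db=C_*\qquad\text{for all }a>0. \tag{3.1}$$

In particular $U\in W^{s,p}_{\rm loc}$.

**Step 1.** *For bounded, compactly supported $z\in W^{s,p}(\mathbb R)$,*

$$\int\varphi(DU_\lambda)\,Dz\,d\mu_1=-\int n_\lambda z. \tag{3.2}$$

This extends the known fact that $U$ solves the homogeneous equation on $(0,\infty)$ [IMS1].

We may take $\lambda=0$. The left side converges absolutely. Remove from it the symmetric cone $\{a,b>0,\ \vartheta<b/a<1/\vartheta\}$, where $0<\vartheta<1$. What remains equals

$$2\int z(a)\int\frac{\varphi(U(a)-U(b))}{|a-b|^{1+sp}}\,db\,da,$$

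with the inner integral taken outside the cone. This rearrangement is justified because the inner integral of the absolute value is at most $C_\vartheta|a|^{-s}$.

For $a<0$ the inner integral is $-n_0(a)/2$. For $a>0$, scale to $a=1$ and substitute $b\mapsto1/b$ on $(1/\vartheta,\infty)$. The inner integral becomes

$$a^{-s}\left[\frac1{sp}+\int_0^\vartheta\frac{(1-b^s)^{p-1}(1-b^{s-1})}{(1-b)^{1+sp}}\,db\right]=\frac{a^{-s}}{sp}\,\frac{(1-\vartheta^s)^p}{(1-\vartheta)^{sp}}.$$

The equality follows by differentiating in $\vartheta$. The right side tends to $0$ as $\vartheta\uparrow1$, which proves (3.2).

**Step 2.** Let $\mathcal W$ be the set of locally bounded $w$ that vanish on some left half-line and satisfy $\int\Phi_{DU}(Dw)\,d\mu_1<\infty$. By (2.1), $\mathcal W$ is a vector space contained in $W^{s,p}_{\rm loc}$. *We claim that $w=U_\lambda-U$ belongs to $\mathcal W$.*

Consider pairs $b<a$. Those with $a\le4|\lambda|+4$ contribute a finite amount, by (3.1). Let $a$ be larger.

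* If $b>a/2$, then $|Dw|\le C\,DU/a$. By (3.1), the integral over these $b$ is at most $Ca^{-2}$.
* If $b\le a/2$, then $DU$ is comparable to $a^s$, so $\Phi_{DU}(Dw)\le Ca^{s(p-2)}\big(w(a)^2+w(b)^2\big)$. We have $|w(\tau)|\le C(1+|\tau|)^{s-1}$, and $w=0$ on $(-\infty,-|\lambda|)$. So the integral over these $b$ is at most $C(a^{-2}+a^{-1-s})$.

Both bounds are integrable at infinity, which proves the claim. In particular $\Lambda<\infty$. Also $\Lambda>0$, because $U_1-U$ is not constant.

**Step 3.** For $R\ge2$ let $\chi_R(a)=\min\{1,(2-a/R)_+\}$. *For $w_1,w_2\in\mathcal W$,*

$$G(U+w_1+\chi_Rw_2)\to G(U+w_1+w_2)\qquad\text{as }R\to\infty. \tag{3.3}$$

*The same holds with $\chi_R(\cdot+1)$ in place of $\chi_R$.*

Let $\chi$ be either cutoff, and let $b<a$. If $a\le1$, then $D\chi=0$. If $a>1$, then

$$|D\chi|\le2\Big(1-\frac{b_+}a\Big)\le\frac2s\,\frac{DU}{U(a)}.$$

Write $D(\chi w_2)=\chi(b)Dw_2+w_2(a)D\chi$. By (2.1) and homogeneity, the integrand of $\mathcal B(U,U+w_1+\chi w_2)$ is at most a constant times

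$$\Phi_{DU}(Dw_1)+\Phi_{DU}(Dw_2)+1_{\{a>1\}}\Big(\frac{DU}{U(a)}\Big)^p\Phi_{U(a)}(w_2(a)).$$

By (3.1), the integral of the last term over $b<a$ is $C_*\int_1^\infty a^{-sp}\Phi_{U(a)}(w_2(a))\,da$. This is finite: restrict the finite integral $\int\Phi_{DU}(Dw_2)\,d\mu_1$ to $a>1$ and to $b$ in a left half-line on which $U=w_2=0$.

The term of $G$ containing $n_0$ does not depend on $R$. Dominated convergence now gives (3.3).

**Step 4.** We use the algebraic identity

$$\beta(\xi,\zeta)=\beta(\xi,\eta)+\beta(\eta,\zeta)+(\varphi(\eta)-\varphi(\xi))(\zeta-\eta).$$

Together with (3.2) it gives, for $z$ as in Step 1,

$$G(U_\lambda+z)=G(U_\lambda)+\mathcal B(U_\lambda,U_\lambda+z)-\int n_\lambda z=G(U_\lambda)+G\big(U+z(\cdot+\lambda)\big). \tag{3.4}$$

Take $\lambda=1$ and $z=\chi_R(U-U_1)$, and let $R\to\infty$. By Step 3,

$$0=G(U)=G(U_1)+G(U_{-1}).$$

Now $G(U_1)=\Lambda$, and scaling gives $G(U_\lambda)=|\lambda|\,G(U_{\operatorname{sgn}\lambda})$. Hence $G(U_\lambda)=\Lambda\lambda$ for every real $\lambda$.

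Finally, let $v$ be as in the statement. We may assume $\mathcal B(U,v)<\infty$, so that $v-U_\lambda\in\mathcal W$. Take $z=\chi_R(v-U_\lambda)$ in (3.4). Since $n_\lambda z=0$, we get $G(U_\lambda+z)\ge\Lambda\lambda$. Let $R\to\infty$ and use (3.3). ∎

## 4. A one-sided Hadamard formula

Define

$$\Lambda_n=\frac\Lambda2\int_{S^{n-1}}|\theta_1|^{sp}\,d\theta. \tag{4.1}$$

**Proposition 6.** *Let $u$ be a solution with boundary slope $\psi$, and let $\sigma$ be a bounded Borel function on $\partial\Omega$. For small $t>0$, let $v_t\in W^{s,p}(\mathbb R^n)$ be compactly supported Borel functions such that:*

* *(a) $|v_t|\le C(\delta+t)^s$;*
* *(b) $|\{v_t\ne0\}\setminus\Omega|\le Ct$;*
* *(c) for a.e. $x\in\partial\Omega$ and every $R>0$,*
$$\big|\{z\in B_R:\ z\cdot\nu(x)<\sigma(x),\ v_t(x+tz)\ne0\}\big|\to0\qquad\text{as }t\downarrow0.$$

*Then*

$$\liminf_{t\downarrow0}\frac{Q(v_t)}t\ge\Lambda_n\int_{\partial\Omega}|\psi|^p\sigma.$$

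*Proof.* **Reduction to lines.** Choose $t_j\downarrow0$ realizing the lower limit. By (c) and dominated convergence, the indicator functions of the sets in (c) tend to zero in $L^1(\partial\Omega\times B_R)$ for each $R$. Pass to a subsequence along which they tend to zero a.e. on $\partial\Omega\times\mathbb R^n$.

Use polar coordinates in $z$, together with (G1) and (G2). It follows that almost every line $\ell$ is regular and has the following property at each $x\in\ell\cap\partial\Omega$. Orient its direction $\theta$ so that $\theta\cdot\nu(x)>0$, and put

$$\kappa=\psi(x)(\theta\cdot\nu(x))^s,\qquad\lambda=\frac{\sigma(x)}{\theta\cdot\nu(x)}.$$

Then (1.2) holds at $x$, and

$$\text{for a.e. }a<\lambda,\qquad v_{t_j}(x+t_ja\theta)=0\ \text{ for all large }j. \tag{4.2}$$

Fix $M>1$ and define

$$q_j(\ell)=\frac1{t_j}\left[\int_{\ell\times\ell}\beta(Du,Dv_{t_j})\,d\mu_1-\int_{(\ell\setminus\Omega)\cap\{d_\ell<Mt_j\}}N_\ell\,v_{t_j}\right].$$

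By (2.3), (2.4), (a) and (b),

$$\frac{Q(v_{t_j})}{t_j}\ge\int q_j(\ell)\,d\ell-CM^{-s}. \tag{4.3}$$

The second term of $q_j(\ell)$ is bounded in absolute value by $CM^{1-s}\#(\ell\cap\partial\Omega)$, which is integrable in $\ell$. The first term is nonnegative. So Fatou's lemma applies to $\int q_j\,d\ell$.

**Blow-up on one line.** Fix a line as above with $\liminf_jq_j(\ell)<\infty$, and pass to a subsequence realizing this lower limit. At each $x\in\ell\cap\partial\Omega$ set

$$\tilde u_j(a)=t_j^{-s}u(x+t_ja\theta),\qquad\tilde v_j(a)=t_j^{-s}v_{t_j}(x+t_ja\theta).$$

Then $|\tilde u_j|\le C|a|^s$, $|\tilde v_j|\le C(1+|a|)^s$, and $\tilde u_j\to\kappa U$ pointwise.

For fixed $R$ and large $j$, the segments of radius $Rt_j$ about the points of $\ell\cap\partial\Omega$ are disjoint. By scaling,

$$\frac1{t_j}\int_{\ell\times\ell}\beta(Du,Dv_{t_j})\,d\mu_1\ge\sum_{x\in\ell\cap\partial\Omega}\int_{(-R,R)^2}\beta(D\tilde u_j,D\tilde v_j)\,d\mu_1. \tag{4.4}$$

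The left side is bounded. By (2.2), $\tilde v_j-\tilde u_j$ is bounded in $W^{sp/\bar p,\,\bar p}(-R,R)$, which embeds compactly in $L^1(-R,R)$. After passing to a further subsequence, at each of the finitely many points $x$ the functions $\tilde v_j$ converge a.e. on $\mathbb R$ to a locally bounded function $v$. By (4.2), $v=0$ a.e. on $(-\infty,\lambda)$.

For large $j$ we have $\tilde u_j=0$ on $(-2M,0)$. Dominated convergence therefore gives

$$t_j^sN_\ell(x+t_ja\theta)\to\varphi(\kappa)\,n_0(a)\qquad\text{for }-M<a<0.$$

By (2.4), these functions are bounded by $C|a|^{-s}$. Apply dominated convergence to the second term of $q_j$, apply Fatou's lemma to (4.4), and let $R\to\infty$. We obtain

$$\liminf_jq_j(\ell)\ge\sum_{x\in\ell\cap\partial\Omega}\Big[\mathcal B(\kappa U,v)-\varphi(\kappa)\int_{-M}^0n_0v\Big].$$

If $\lambda\ge-M$, the bracket is at least $\Lambda|\kappa|^p\lambda$. This is trivial for $\kappa=0$. Otherwise the bracket equals $|\kappa|^pG(v/\kappa)$, and Lemma 5 applies.

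If $\lambda<-M$, the bracket is at least $-CM^{1-s}$, and $|\theta\cdot\nu(x)|<\|\sigma\|_\infty/M$.

Thus, for almost every line,

$$\liminf_jq_j(\ell)\ge\sum_{x\in\ell\cap\partial\Omega}\Big[\Lambda|\psi|^p\sigma\,|\theta\cdot\nu|^{sp-1}-CM^{1-s}\,1_{\{|\theta\cdot\nu|<\|\sigma\|_\infty/M\}}\Big].$$

**Integration over lines.** Integrate this inequality using (G1), which contributes a factor $|\theta\cdot\nu|$. With (4.3) we get

$$\liminf_{t\downarrow0}\frac{Q(v_t)}t\ge\Lambda_n\int_{\partial\Omega}|\psi|^p\sigma-CM^{-s}.$$

Let $M\to\infty$. ∎

## 5. Sliding the level sets towards a plane

### 5.1 Subsets of the line

For a bounded Borel set $A\subset\mathbb R$, let $H_A(\rho)=|[-\rho,\rho]\setminus A|$. For $t\ge0$ define

$$A^t=\{a:\ a+t\operatorname{sgn}a\in A\}\ \cup\ \{a:\ H_A(|a|+t)<2t\}.$$

The second set is $(-r,r)$, where $r\ge0$ is the least number with $H_A(r+t)=2t$. So the part of $A$ in $[-r-t,r+t]$, which has measure $2r$, is replaced by $(-r,r)$. The rest of $A$ moves a distance $t$ towards the origin.

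We record five properties.

**(S1)** *We have $|A^t|=|A|$, and $A\subset A'$ implies $A^t\subset A'^t$. For any two sets, $|A^t\setminus A'^t|\le|A\setminus A'|$.*

The first two claims are immediate. The third follows from them, because $A^t\setminus A'^t\subset A^t\setminus(A\cap A')^t$.

**(S2)** *If $[a-t,a+t]\subset A$, then $a\in A^t$. If $[a-t,a+t]\cap A=\emptyset$, then $a\notin A^t$. Open intervals centred at $0$ are fixed.*

These follow directly from the definition.

**(S3)** *Up to null sets, $(A^t)^\tau=A^{t+\tau}$. The map $t\mapsto1_{A^t}$ is continuous in $L^1$.*

The first claim follows from the definition and the identity $H_{A^t}(\rho)=(H_A(\rho+t)-2t)_+$. For the second, note that the first set in the definition depends continuously on $t$ in $L^1$. The central intervals at two times $t,\tau$ are nested. So one of $|A^t\setminus A^\tau|$ and $|A^\tau\setminus A^t|$ is small when $|t-\tau|$ is small, and the two are equal by (S1).

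**(S4)** *Let $A$ be a finite union of intervals with disjoint closures. Let $T(A)>0$ be the minimum of $1$, the half-lengths of the gaps, and the absolute values of the nonzero midpoints. For $t<T(A)$, up to a null set, $A^t$ is obtained by translating each interval by $-t\operatorname{sgn}(\text{its midpoint})$.*

To check this, let $a_0<a_1$ be the endpoints of an interval nearest to $0$. By symmetry assume $a_0+a_1\ge0$. If $a_0+a_1=0$, then $r=a_1$. Otherwise $r=(t-a_0)_+$. In both cases the other intervals lie outside $(-r-t,r+t)$, and the claim follows from the description of $A^t$.

**(S5)** *We have*

$$\int_Aa^2\,da-\int_{A^t}a^2\,da\ge t\int_{A\cap\{|a|>|A|/2+t\}}|a|\,da.$$

Indeed, $(-r,r)$ has the least second moment among sets of measure $2r$. Moreover $r\le|A|/2$, and $a^2-(|a|-t)^2\ge t|a|$ for $|a|\ge t$.

The next lemma is where the reflection inequality enters. Write $I_k(A,A')=\int_A\int_{A'}k(a-b)\,db\,da$.

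**Lemma 7.** *Let $A,A'\subset(-R,R)$ be Borel. Let $k\in C^1([-2R,2R])$ be even, and nonincreasing on $[0,2R]$. Then*

$$0\le I_k(A^t,A'^t)-I_k(A,A')\le8R^2\|k'\|_\infty\,t.$$

*Proof.* By (S1) and approximation, we may assume that $A$ and $A'$ are finite unions of intervals. They remain so under the flow. By (S3), it suffices to show that the right derivative at $t=0$ lies in $[0,8R^2\|k'\|_\infty]$. By (S4) this derivative exists. The upper bound holds because relative speeds are at most $2$.

For the lower bound, take one interval from each set. If their midpoints agree, they move together. Otherwise call them $(m-l,m+l)$ and $Y$, where $Y$ has midpoint $m'<m$. The derivative of their interaction with respect to $m$ is

$$\int_Y\big[k(m+l-b)-k(m-l-b)\big]db=-\int_{b<m}\big[1_Y(b)-1_Y(2m-b)\big]\big[k(m-l-b)-k(m+l-b)\big]db.$$

Here we reflected across $m$. The first bracket on the right is nonnegative because $m'<m$. Where it is nonzero, the second is nonnegative because $k$ is even and nonincreasing. So the interaction is a nonincreasing function of $m-m'>0$. By (S4), $m-m'$ does not increase under the flow. Summing over all pairs proves the lemma. ∎

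### 5.2 Functions

Write $x=(x_1,x')$. For $0\le v\in C_c(\mathbb R^n)$ put

$$A_{h,x'}=\{a:v(a,x')>h\},\qquad v^t(x)=\sup\{h>0:\ x_1\in(A_{h,x'})^t\},$$

with $\sup\emptyset=0$. The function $v^t$ is Borel, and $(\sqrt v)^t=\sqrt{v^t}$. By (S1), the slices of $\{v^t>h\}$ agree with $(A_{h,x'})^t$ up to null sets. Hence $v^t$ and $v$ are equimeasurable. By (S2),

$$\min_{|\tau|\le t}v(x+\tau e_1)\le v^t(x)\le\max_{|\tau|\le t}v(x+\tau e_1). \tag{5.1}$$

Let $\omega_q(v,t)=\sup_{|h|\le t}\|v(\cdot+h)-v\|_q$. We claim that

$$\|v^t-v\|_q\le C\,\omega_q(v,t)\qquad\text{for }q=1,2. \tag{5.2}$$

First, the map $v\mapsto v^t$ is a contraction in $L^q$. This follows from (S1) and the formulas, valid for $a,b\ge0$,

$$(a-b)_+=\int_0^\infty1_{\{a>h\ge b\}}\,dh,\qquad(a-b)_+^2=2\iint_{0<h<h'}1_{\{a>h',\ b\le h\}}\,dh\,dh'.$$

Next, let $w$ be a mollification of $v$ at scale $t$. Then $\|v-w\|_q+t\|\nabla w\|_q\le C\omega_q(v,t)$, while (5.1) gives $\|w^t-w\|_q\le2t\|\nabla w\|_q$. The triangle inequality proves (5.2).

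**Proposition 8.** *Let $0\le v\in C_c(\mathbb R^n)\cap W^{s,p}(\mathbb R^n)$ satisfy $\int x_1v=0$. Then $E(v^t)\le E(v)$. Moreover, either $v$ is even in $x_1$ and nonincreasing in $|x_1|$, or there is $\gamma>0$ such that*

$$E(v^t)\le E(v)-\gamma t\qquad\text{for all small }t>0.$$

*Proof.* Let $\operatorname{supp}v\subset B_R$. For $0<\varepsilon\le1$, let $E_\varepsilon$ be the energy with the integrable kernel $(|x-y|^2+\varepsilon^2)^{-(n+sp)/2}$. We use a layer-cake formula, in the manner of [AL]:

$$\frac{|a-b|^p}p=\frac{a^p+b^p}p-(p-1)\int_0^a\!\!\int_0^b|h-h'|^{p-2}\,dh'\,dh\qquad(a,b\ge0).$$

Let $d\pi=dh\,dh'\,dx'\,dy'$ on the bounded set where $0<h,h'<\max v$ and $|x'|,|y'|<R$. Write $A=A_{h,x'}$ and $A'=A_{h',y'}$, and put

$$k(a)=(a^2+|x'-y'|^2+\varepsilon^2)^{-(n+sp)/2}.$$

By equimeasurability,

$$E_\varepsilon(v)-E_\varepsilon(v^t)=(p-1)\int|h-h'|^{p-2}\big[I_k(A^t,A'^t)-I_k(A,A')\big]\,d\pi.$$

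There is $\kappa_0>0$, independent of $\varepsilon,x',y'$, such that $k(a)+\kappa_0a^2$ is nonincreasing on $[0,2R]$. By Lemma 7 for this kernel, the bracket is at least $\kappa_0g_t$, where

$$g_t=I_{a^2}(A,A')-I_{a^2}(A^t,A'^t).$$

Lemma 7 for the kernel $-a^2$ gives $0\le g_t\le Ct$. Letting $\varepsilon\downarrow0$, we obtain

$$E(v^t)\le E(v)-(p-1)\kappa_0\int|h-h'|^{p-2}g_t\,d\pi. \tag{5.3}$$

This proves the first claim.

Since $\int x_1v=0$, expanding $(x_1-y_1)^2$ gives

$$\int g_t\,d\pi=2\|v\|_1\int x_1^2(v-v^t)+2\Big(\int x_1v^t\Big)^2.$$

By (S5),

$$\liminf_{t\downarrow0}\frac1t\int x_1^2(v-v^t)\ge\iint\Big(\int_{A_{h,x'}\cap\{|a|>|A_{h,x'}|/2\}}|a|\,da\Big)dh\,dx'.$$

If the right side is zero, almost every $A_{h,x'}$ is a centred interval up to a null set. By continuity, $v$ is then even in $x_1$ and nonincreasing in $|x_1|$.

Otherwise $\int g_t\,d\pi\ge2\gamma_1t$ for small $t$, with $\gamma_1>0$. Since $g_t\le Ct$, we can fix $\eta>0$ so that the region $|h-h'|<\eta$ contributes at most $\gamma_1t$. On the remaining region $|h-h'|^{p-2}$ is bounded below. The second claim now follows from (5.3). ∎

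### 5.3 The velocity of the boundary

**Lemma 9.** *Let $u$ be continuous with $0\le u\le C\delta^s$. Then $v_t=u^t$ satisfies (a), (b) and (c) of Proposition 6, for a bounded Borel function $\sigma$ with $\int_{\partial\Omega}\sigma=0$.*

*Proof.* Property (a) follows from (5.1).

Define $\Omega^t$ by applying the flow to each slice $\Omega_{x'}=\{a:(a,x')\in\Omega\}$. By (S1), $\{u^t\ne0\}\subset\Omega^t$. By (S2) and (G1), $|\Omega^t\setminus\Omega|\le2t\,\mathcal H^{n-1}(\partial\Omega)$. This proves (b).

Let $Z\subset\mathbb R^{n-1}$ be a Borel null set outside which the lines $\mathbb R\times\{x'\}$ are regular. If $x\in\partial\Omega$ and $x'\notin Z$, then $x_1$ is an endpoint of exactly one interval of $\Omega_{x'}$. Let $V(x)$ be minus the sign of the midpoint of that interval. If $x'\in Z$, put $V(x)=0$. Define

$$\sigma=V\nu_1.$$

At the two endpoints of an interval, $V$ takes the same value and $\nu_1$ has opposite signs. So (G1) gives $\int_{\partial\Omega}\sigma=0$.

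It remains to prove (c). For $j\in\mathbb N$ and $i\in\{-1,0,1\}$, let

$$P_{j,i}=\{y\in\partial\Omega:\ y'\notin Z,\ \text{and either }V(y)\ne i\text{ or }T(\Omega_{y'})\le1/j\}.$$

Every $x\in\partial\Omega$ lies outside $P_{j,V(x)}$ for some $j$. By (G4), for a.e. $x$ such a set $P=P_{j,V(x)}$ satisfies $\mathcal H^{n-1}(P\cap B_r(x))=o(r^{n-1})$. Fix such a point $x$ at which (G3) also holds. Fix $R>0$ and let $t<1/j$.

Consider a line $\mathbb R\times\{y'\}$, with $y'\notin Z$, that misses $P\cap B_{(R+2)t}(x)$. We claim that on this line the sets $\Omega^t$ and $\Omega+tV(x)e_1$ agree a.e. inside $B_{Rt}(x)$.

* If the line contains no point of $\partial\Omega\cap B_{(R+2)t}(x)$, both sets agree with $\Omega$ there, by (S2).
* Otherwise $T(\Omega_{y'})>t$, so by (S4) each endpoint $y$ moves by $tV(y)e_1$. The endpoints in $B_{(R+2)t}(x)$ have $V(y)=V(x)$. The motion of the other endpoints does not affect $B_{Rt}(x)$.

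The excluded values of $y'$ form a set of measure $o(t^{n-1})$. Therefore

$$\big|\big(\Omega^t\,\triangle\,(\Omega+tV(x)e_1)\big)\cap B_{Rt}(x)\big|=o(t^n).$$

By (G3), $(\Omega^t-x)/t$ converges in $L^1_{\rm loc}$ to $\{z:z\cdot\nu(x)>\sigma(x)\}$. This proves (c). ∎

## 6. The nonlinear remainder

We use two kinds of deformation: the sliding $v\mapsto v^t$, and the dilations $v\mapsto v(\cdot/(1\pm t))$. Estimate (5.2) also holds for dilations of functions supported in a fixed ball, by the same mollification argument.

**Lemma 10.** *Let $u$ be a solution with $|u|\le C\delta^s$, and assume one of (F1)–(F4). Let $v_t=u(\cdot/(1\pm t))$ or, if $u\ge0$, let $v_t=u^t$. Then*

$$\limsup_{t\downarrow0}\frac{\mathcal R(v_t)}t\le0.$$

*Proof.* The functions $v_t$ take values in the range of $u$ and converge to $u$ uniformly.

Under (F1), $F$ is concave, so $\mathcal R(v_t)\le0$. This is the only case needed for Theorem 1.

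Under (F4), uniform continuity of $f$ gives $|\mathcal R(v_t)|\le o(1)\|v_t-u\|_1$. By (5.2), $\|v_t-u\|_1\le Ct$.

In the remaining cases, for $v$ with values in the range of $u$,

$$\mathcal R(v)\le C\|v-u\|_2^2\ \ \text{under (F2)},\qquad\mathcal R(v)\le C\|\sqrt v-\sqrt u\|_2^2\ \ \text{under (F3)}. \tag{6.1}$$

The first bound is immediate. For the second, consider $\int_a^b(f(\tau)-f(a))\,d\tau$. If $a>0$ and $a/2\le b\le2a$, it is at most $K(b-a)\log(b/a)$. Otherwise it is at most $C|b-a|$. In each case the bound is at most $C(\sqrt b-\sqrt a)^2$.

By (5.2), it suffices to prove that $\omega_2(u,t)^2=o(t)$ under (F2), and that $\omega_2(\sqrt u,t)^2=o(t)$ under (F3).

**An estimate for translations.** For $|h|\le1$ put

$$u_h=u(\cdot+h),\qquad w=u_h-u,\qquad S_h=\int\beta(Du,Du_h)\,d\mu<\infty.$$

We have $J(u_h)=J(u)$. Also $|u_h|\le C|h|^s$ outside $\Omega$, and $|\{u_h\ne0\}\setminus\Omega|\le C|h|$ because $\Omega$ has finite perimeter. So (2.6), and (2.5) with $r=|h|$, give

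$$S_h\le C|h|+\mathcal R(u_h). \tag{6.2}$$

Under (F3) we need one more estimate. Since $\Omega$ is Lipschitz, there is $c_1>0$ such that for each $x\in\Omega$ the set $\Omega^c\cap B_{2\delta(x)}(x)$ contains a ball of radius $2c_1\delta(x)$. If $c_1\delta(x)>|h|$, then both $u$ and $u_h$ vanish on the concentric ball of half that radius. Restrict the integral $S_h$ to such $x$ and to $y$ in this smaller ball. Since $u+|w|$ is comparable to $\delta^s$ at such $x$, we get

$$\int_{\{c_1\delta>|h|\}}w^2\delta^{-2s}\le C\int_{\{c_1\delta>|h|\}}\Phi_u(w)\,\delta^{-sp}\le CS_h.$$

On this set $(\sqrt{u_h}-\sqrt u)^2\le Cw^2\delta^{-s}$. The rest of $\{u+u_h>0\}$ has measure at most $C|h|$, and $u+u_h\le C|h|^s$ there. By the Cauchy–Schwarz inequality,

$$\|\sqrt{u_h}-\sqrt u\|_2^2\le C|h|^{1+s}+C\|w\|_2\,S_h^{1/2}\qquad\text{under (F3)}. \tag{6.3}$$

Combining (6.1)–(6.3), we find under either (F2) or (F3) that

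$$S_h\le C\big(|h|+\|w\|_2^2\big). \tag{6.4}$$

**Iteration.** If $p\le2$, put $\alpha=sp/2$. If $p>2$, choose $\alpha\in(\frac12-\frac1p,s)$. In both cases $\alpha+1/\bar p>1/2$. By (2.2),

$$[w]_{H^\alpha}^{\bar p}\le C\int|Dw|^{\bar p}\,d\mu\le CS_h.$$

For $p>2$, the first inequality is the embedding $W^{s,p}\subset H^\alpha$ for functions supported in a fixed ball.

Now use

$$2w=(u_{2h}-u)-(w(\cdot+h)-w),\qquad\|w(\cdot+h)-w\|_2\le C|h|^\alpha[w]_{H^\alpha}.$$

With $\omega(t)=\omega_2(u,t)$, estimate (6.4) gives

$$\omega(t)\le\tfrac12\omega(2t)+Ct^{\alpha+1/\bar p}+Ct^\alpha\omega(t)^{2/\bar p}.$$

Fix $\varepsilon>0$. If $p\le2$, the last term is at most $\varepsilon\omega(t)$ for small $t$. If $p>2$, it is at most $\varepsilon\omega(t)+C_\varepsilon t^{\alpha p/(p-2)}$, and $\alpha p/(p-2)>1/2$. So there is $\gamma\in(\frac12,1)$, independent of $\varepsilon$, such that for small $t$

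$$\omega(t)\le\frac{\omega(2t)}{2(1-\varepsilon)}+C_\varepsilon t^\gamma.$$

Choose $\varepsilon$ with $2^\gamma<2(1-\varepsilon)$. Iteration gives $\omega(t)\le Ct^\gamma$, which settles (F2).

Under (F3), (6.4) now gives $S_h\le C|h|$. Then (6.3) gives $\omega_2(\sqrt u,t)^2\le C(t^{1+s}+t^{\gamma+1/2})=o(t)$. ∎

Under (a) and (b) of Proposition 6 we have $\int_{\Omega^c}|v_t|=O(t^{1+s})$. So if a family from Lemma 10 satisfies the hypotheses of Proposition 6, identity (2.6) yields

$$\liminf_{t\downarrow0}\frac{J(v_t)-J(u)}t\ge\Lambda_n\int_{\partial\Omega}|\psi|^p\sigma. \tag{6.5}$$

## 7. Proofs of the theorems

### Proof of Theorem 2

**Radial symmetry.** Translate so that $\int x\,u(x)\,dx=0$. Take any direction and rotate it to $e_1$.

By Proposition 8, $u^t\in W^{s,p}(\mathbb R^n)$. By equimeasurability, $J(u^t)-J(u)=E(u^t)-E(u)$. Lemma 9 and (6.5), with $\psi\equiv c$, give

$$\liminf_{t\downarrow0}\frac{E(u^t)-E(u)}t\ge\Lambda_n\,c^p\int_{\partial\Omega}\sigma=0.$$

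This excludes the second alternative in Proposition 8. So $u$ is even in $x_1$ and nonincreasing in $|x_1|$.

The direction was arbitrary. Hence $u$ is radial and nonincreasing, and $\{u>0\}$ is a ball $B_\rho\subset\Omega$.

**The function $u$ is not constant on any ball in $\Omega$.** Suppose that $u\equiv h$ on an open ball $O\subset\Omega$. Testing the equation with functions in $C_c^\infty(O)$ gives

$$\Theta(x):=2\int\frac{\varphi(h-u(y))}{|x-y|^{n+sp}}\,dy=f(h)\qquad\text{for all }x\in O.$$

Choose $x,\bar x\in O$ on the same ray from $0$, with $|x|<|\bar x|$. Let $H$ be the half-space of points closer to $x$ than to $\bar x$, and let $y\mapsto\bar y$ be the reflection in $\partial H$.

Since $0\in H$, we have $u(y)\ge u(\bar y)$ for $y\in H$. The inequality is strict on a set of positive measure, because otherwise the barycentre of $u$ would lie on $\partial H$. The reflection inequality now gives

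$$\Theta(\bar x)-\Theta(x)=2\int_H\big[\varphi(h-u(\bar y))-\varphi(h-u(y))\big]\Big[\frac1{|x-y|^{n+sp}}-\frac1{|\bar x-y|^{n+sp}}\Big]dy>0.$$

This is a contradiction.

**Conclusion.** The function $u$ vanishes on the open set $\Omega\setminus\overline{B_\rho}$, so that set is empty. Thus $B_\rho\subset\Omega\subset\overline{B_\rho}$, and $\Omega=B_\rho$ because $\Omega$ is open. Finally, $u$ is not constant on any annulus in $B_\rho$, so it is strictly decreasing. This proves Theorem 2, and with it Theorem 1. ∎

### Proof of Theorem 3

Let $\epsilon=\pm1$ and $v_t(x)=u(x/(1+\epsilon t))$. We check the hypotheses of Proposition 6.

Property (a) holds because $\Omega$ is bounded. Property (b) follows from the dilation version of (5.2), applied to $1_\Omega\in BV$. For (c), note that

$$\frac{x+tz}{1+\epsilon t}=x+t\,\frac{z-\epsilon x}{1+\epsilon t}.$$

So (G3) gives (c) with $\sigma(x)=\epsilon\,x\cdot\nu(x)$.

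By scaling, $J(v_t)=(1+\epsilon t)^{n-sp}E(u)-(1+\epsilon t)^n\int F(u)$. Hence (6.5) reads

$$\epsilon\Big[(n-sp)E(u)-n\int_\Omega F(u)\Big]\ge\epsilon\,\Lambda_n\int_{\partial\Omega}|\psi|^p\,x\cdot\nu.$$

This holds for both signs of $\epsilon$, so it is an equality. Testing the equation with $u$ gives $pE(u)=\int_\Omega uf(u)$, and the identity follows. ∎
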